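\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Et}{\widetilde{\mathbb{E}}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Average kissing numbers and closest pairs\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By a packing we mean a finite family $P$ of closed balls in $\R^d$, of
arbitrary positive radii, no two of which share an interior point. Its
\emph{nerve} is the graph on $P$ whose edges are the kissing pairs, and its
average kissing number $k(P)$ is the average degree of the nerve. Put
$$k(n,d)=\max\{k(P)\mid P\text{ is a packing of $n$ balls in }\R^d\},$$
and define $k_c(n,d)$ in the same way using congruent balls. Throughout,
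logarithms are natural and
$$L=\log\Bigl(2+\frac d{\log n}\Bigr).$$

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that, if $d\ge2$ and $n=d^a$ for a
real number $a\ge2$, then
$$n^{1-13\log a/\log d}\ \le\ k_c(n,d)\ \le\ k(n,d)\ \le\ 49\,n^{1-c/L}.$$
\end{theorem}

The upper bound is the new part. Since $L\le2\log d$, the largest possible
edge density of a nerve lies between $e^{-13a\log a}$ and $O(e^{-ca/2})$.
In particular, a fixed positive fraction of all pairs of balls can kiss if
and only if the dimension is at least a fixed positive power of the number of
balls. At the other end, in dimension $d=C\log n$ with $C\ge2$, a packing has
$O(n^{2-1/O(\log C)})$ kissing pairs.

Kuperberg and Schramm \cite{KS} introduced the average kissing number as a
test for whether a graph can be a nerve. They showed that it is at most twice
the ordinary kissing number, so that $k(n,d)\le2^{O(d)}$. In fixed dimension
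much more is now known. The supremum over $n$ lies between $12.612$ and
$13.327$ for $d=3$, and it equals $240$ for $d=8$ and $196560$ for $d=24$
\cite{EKZ,BG}; see also \cite{Gl,DKO}. These upper bounds all examine the
neighbors of a single ball. One ball can kiss all the others as soon as
$d\ge5\log n$ and $n$ is large, and from there on bounds that depend only on
$d$ are of little use. Dense nerves do occur in this range. They come from
error-correcting codes \cite{Alon,ABV,KM}, and our lower bound is the
construction of Karthik and Manurangsi \cite{KM} with the parameters written
out. As for obstructions, large complete bipartite graphs cannot be nerves of
congruent balls in low dimension \cite{FM,DKL}. However, excluding a complete
bipartite graph with about $d$ vertices saves only a factor $n^{O(1/d)}$ in
the number of edges, which is bounded when $d\ge\log n$.

The bound $2^{O(d)}$ has a well-known algorithmic counterpart: the closest
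pair among $n$ points can be found in time nearly linear in $n$ but
exponential in $d$ \cite{BS}. What happens at and beyond logarithmic dimension
is a basic question of computational geometry \cite{Wi,DKL,KM}. The proof of
Theorem~\ref{main} also has an algorithmic counterpart.

\begin{theorem}\label{alg}
There are an absolute constant $c>0$ and a randomized algorithm which, given
$n\ge2$ distinct points of $\R^d$, finds all pairs at the minimum Euclidean
distance in expected time
$$n^{2-c/L}\,(d\log n)^{O(1)}.$$
The answer is exactly correct with probability at least $1-1/n$.
\end{theorem}

(Time is measured on a real RAM that can take square roots and integer parts
and can draw uniform and Gaussian random numbers.)

Thus the exact Euclidean closest pair problem is solvable in truly
subquadratic time in dimension $C\log n$, for every constant $C$. We know of
no earlier algorithm that does this for arbitrary point sets. For points of
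$\{0,1\}^d$ it was done by Alman and Williams \cite{AW}, and the best exponent
known to us is $2-1/O(\sqrt C\log^{3/2}C)$, due to Alman, Chan and Williams
\cite{ACW}. Theorem~\ref{alg} gives $2-1/O(\log C)$.

Assuming the Strong Exponential Time Hypothesis, there are limits to any
improvement. The exponent for closest pair cannot stay below a constant less
than $3/2$ as $C\to\infty$, and it cannot stay below a constant less than $2$
in all polylogarithmic dimensions \cite{KM}. Under the same hypothesis the
furthest pair and the bichromatic closest pair require time $n^{2-o(1)}$ even
in dimension $(\log\log n)^3$ \cite{Wi}. So it is essential that the algorithm
uses the packing condition.

Both theorems rest on a dimension-free inequality for the moments of the inner
product of two independent random vectors, which we prove first. Its constants,
and hence the constant $c$, are very poor, and nothing here improves the bounds
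in low dimensions. We also do not close the gap between $a$ and $a\log a$; see
Remark~\ref{gap}.

\section{The moment inequality}

Let $X$ be a random vector in $\R^d$ that takes finitely many values and is
not identically zero. Let $X'$ be an independent copy, and put
$$M_p=M_p(X)=\|X\cdot X'\|_p=\bigl(\E|X\cdot X'|^p\bigr)^{1/p}.$$
The dot product is extended bilinearly to $\C^d$. A standard complex Gaussian
vector $g$ is normalized by $\E\,gg^*=I$. The next theorem says that $M_p$
grows at a definite rate with $p$, unless a single direction accounts for it.

\begin{theorem}\label{mom}
There is an absolute constant $\Lambda\ge1$ with the following property. If
$j$ is a positive multiple of $4$ and $M_{2j}\le e^{1/80}M_j$, then some unit
vector $u\in\R^d$ satisfies
$$\|u\cdot X\|_j^2\ \ge\ M_j/\Lambda.$$
Moreover, if $g_1,\dots,g_{j-1}$ are independent standard complex Gaussian
vectors, then with probability at least $\Lambda^{-j}$ such a $u$ is obtained
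by normalizing the real or the imaginary part of
$$w=\E_X\bigl[(g_1\cdot X)\cdots(g_{j-1}\cdot X)\,X\bigr].$$
\end{theorem}

Tensors carry the Euclidean norm of their entries. For independent real random
vectors $X,Y$ and a positive integer $p$,
\begin{equation}\label{tens}
\E(X\cdot Y)^p=\langle\E X^{\otimes p},\E Y^{\otimes p}\rangle.
\end{equation}
Hence $\E(X\cdot X')^p\ge0$ for all $p$. For even $p$ and a unit vector $u$,
the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\E(X\cdot Y)^p\le\bigl(M_p(X)M_p(Y)\bigr)^{p/2},\qquad
\E(u\cdot X)^p\le M_p(X)^{p/2}.
\end{equation}

The analogous statement for $j=2$ shows where the direction comes from. Let
$\Sigma=\E XX^{\mathsf T}$, scaled so that $M_2^2=\tr\Sigma^2=1$. Then
$$1=\bigl(\E X^{\mathsf T}\Sigma X\bigr)^2
\le\langle\E X^{\otimes4},\Sigma\otimes\Sigma\rangle.$$
We may replace $\Sigma\otimes\Sigma$ by its symmetrization, whose squared norm
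is $(1+2\tr\Sigma^4)/3$. So $M_4^4\ge3/(1+2\tr\Sigma^4)$, and $M_4$ can be
close to $M_2$ only if $\Sigma$ has a large eigenvalue.

For large $j$ the difficulty is to lose only a factor $e^{O(j)}$, whatever the
dimension. The first step below is the identity behind the product test of
Harrow and Montanaro \cite{HM}. Contracting a symmetric tensor one slot at a
time and conditioning on the outcome is a device from proofs of quantum de
Finetti theorems \cite{BH}. The statement itself was suggested by the theorem
of Jin, Milojevi\'c, Tomon and Zhang \cite{JMTZ} that a graph with no very
negative eigenvalue contains a large clique.

\begin{proof}[Proof of Theorem~\ref{mom}]
Scale $X$ so that $M_j=1$. Then $T=\E X^{\otimes j}$ has norm $1$, and
$U=\E X^{\otimes2j}$ has $\|U\|^2\le e^{j/40}$.

For a symmetric tensor $S$ and $z\in\C^d$, let $S[z]$ be the bilinear
contraction of one slot of $S$ with $z$, and let $S[z^i]$ be the contraction
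of $i$ slots. Take independent standard complex Gaussian vectors
$g_1,\dots,g_j$. For $A\subset[j]=\{1,\dots,j\}$, let $T_A$ be the contraction
of $T$ with all $g_l$, $l\in A$. It is almost surely nonzero. We have
$T_{[j-1]}=w$, and we write $F=T_{[j]}=w\cdot g_j$. For $A\ne[j]$, define a
positive semidefinite Hermitian matrix $\rho_A$ of trace $1$ by
$$\|T_A[z]\|^2=\|T_A\|^2\,z^*\rho_Az\qquad(z\in\C^d).$$
For $l\notin A$, the variable $g_l^*\rho_Ag_l$ is, given $g_A=(g_l)_{l\in A}$,
a convex combination of exponential variables of mean $1$. Its $r$-th moment
is therefore at most $r!$. Consequently, for $A\subset B\subset[j]$ and every
integer $r\ge1$,
\begin{equation}\label{hyp}
\E\bigl[\|T_B\|^{2r}\bigm|g_A\bigr]\le(r!)^{|B\setminus A|}\,\|T_A\|^{2r},
\quad\text{with equality for }r=1.
\end{equation}

\medskip\noindent\emph{Step 1: the fourth moment of $F$ is nearly extremal.}
Let $Z=\E|F|^4$. If $\Pi$ is the orthogonal projection of $\C^d\otimes\C^d$
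onto the symmetric tensors, then $\E(g\otimes g)(g\otimes g)^*=2\Pi$. Pairing
the $l$-th slots of the two factors of $T\otimes T$ for each $l$, we get
$Z=2^j\|\Pi^{\otimes j}(T\otimes T)\|^2$. Since $U$ is fixed by
$\Pi^{\otimes j}$,
$$1=\bigl(\E\langle T,X^{\otimes j}\rangle\bigr)^2
\le\E\langle T,X^{\otimes j}\rangle^2=\langle U,T\otimes T\rangle
\le\|U\|\,\|\Pi^{\otimes j}(T\otimes T)\|.$$
Hence
\begin{equation}\label{Z}
Z\ge2^je^{-j/40}\ge1.
\end{equation}

\medskip\noindent\emph{Step 2: a few of the $g_l$ predict the direction of $w$.}
Let $\Et$ denote expectation for the probability measure with density
$|F|^4/Z$. The $g_l$ are exchangeable under this measure. Let
$v=\overline w/|w|$, so that $F=|w|\,v^*g_j$. A standard complex Gaussian
number $\xi$ has $\E|\xi|^6/\E|\xi|^4=3$, and so
$$\Et\bigl[g_jg_j^*\bigm|g_1,\dots,g_{j-1}\bigr]=I+2vv^*.$$
For $A\subset[j-1]$ of size $h$, the number $q_h=\Et\,v^*\rho_Av$ depends only
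on $h$. By exchangeability,
$$\Et\,\frac{\|T_{[h+1]}\|^2}{\|T_{[h]}\|^2}=\Et\,g_j^*\rho_{[h]}g_j=1+2q_h.$$
By \eqref{hyp} and \eqref{Z},
$$\Et\,\|T_{[j/4]}\|^{-2}\le Z^{-1}2^{3j/4}\,\E\|T_{[j/4]}\|^2
\le\bigl(2e^{-1/10}\bigr)^{-j/4}.$$
All the $\log\|T_A\|$ are integrable under $\Et$, because
$\Et\|T_A\|^{\pm2}<\infty$ by \eqref{hyp}. Two applications of Jensen's
inequality now give
$$\sum_{h=0}^{j/4-1}\log(1+2q_h)\ \ge\ \Et\log\|T_{[j/4]}\|^2
\ \ge\ \frac j4\log\bigl(2e^{-1/10}\bigr).$$
As $2e^{-1/10}>1.8$, we can fix $h<j/4$ with $q_h\ge0.4$.

\medskip\noindent\emph{Step 3: disjoint sets make correlated predictions.}
Choose disjoint sets $A_1,A_2,A_3\subset[j-1]$ of size $h$. Write
$\rho_l=\rho_{A_l}$ and $\sigma=v^*(\rho_1+\rho_2+\rho_3)v$, so that
$\Et\sigma\ge1.2$. Since $\rho_l^2\preceq\rho_l\preceq I$,
$$\sigma^2\le|\rho_1v+\rho_2v+\rho_3v|^2
\le\sigma+\sum_{l\ne l'}\|\rho_l^{1/2}\rho_{l'}^{1/2}\|_{\rm op}
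\le\sigma+\sum_{l\ne l'}\sqrt{\tr\rho_l\rho_{l'}}.$$
We have $\Et(\sigma^2-\sigma)\ge0.24$, and the six terms of the last sum have
the same distribution. Thus $\Et\sqrt{\tr\rho_1\rho_2}\ge0.04$. With $A=A_1$
and $B=A_2$,
\begin{equation}\label{corr}
\Et\tr\rho_A\rho_B\ge1/625.
\end{equation}

\medskip\noindent\emph{Step 4: return to independent vectors.}
Enlarge the probability space by a random unit vector $y\in\C^d$ whose
conditional law is given by
\begin{equation}\label{y}
\E\bigl[\phi(y)\bigm|g_1,\dots,g_j\bigr]
=\E\bigl[\phi(v)\,|w|^2\bigm|g_B\bigr]\big/\|T_B\|^2.
\end{equation}
By \eqref{hyp} this is a probability law. Under $\E$ the vector $y$ is
independent of $g_A$, and under $\Et$ it has the same conditional law
\eqref{y}. For $\phi(y)=|y^*z|^2$ the right side of \eqref{y} is
$\|T_B[z]\|^2/\|T_B\|^2$. So $yy^*$ has conditional mean $\rho_B$, and
\eqref{corr} says that $\Et\,y^*\rho_Ay\ge1/625$.

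Let $N=j-h$ be the order of $T_A$, and put
$R_i=\|T_A[y^i]\|^2/\|T_A\|^2\le1$. Thus $R_1=y^*\rho_Ay$. For fixed $g_A$ and
$y$, split each of the $N$ slots into $\C\overline y$ and its orthogonal
complement. The squared norms of the $2^N$ components of $T_A/\|T_A\|$ form a
permutation-invariant probability distribution. If $W$ is the number of slots
in $\C\overline y$ under this distribution, then by convexity
$$R_i=\E_W\frac{W(W-1)\cdots(W-i+1)}{N(N-1)\cdots(N-i+1)}
\ge\E_W\Bigl(\frac{W-i+1}N\Bigr)_+^i\ge\Bigl(R_1-\frac{i-1}N\Bigr)_+^i.$$
Take $i=\lceil j/2500\rceil$. Then $i\le j/4$ and $(i-1)/N\le1/1250$. By
convexity again, $\Et R_i\ge1250^{-i}\ge6^{-j}$.

For a unit vector $z$ put $\Phi(z)=\|T[z^i]\|^2\le1$. Because $y$ is
independent of $g_A$ under $\E$,
$$\E\,\|T_A\|^2R_i^2\le\E\,\|T_A[y^i]\|^2=\E\,\Phi(y).$$
By \eqref{hyp}, $\E\bigl[|F|^8/\|T_A\|^2\bigr]\le24^{j-h}\,\E\|T_A\|^6\le24^j$.
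So \eqref{Z} and the Cauchy--Schwarz inequality give
$$6^{-j}\le\Et R_i\le\E\,|F|^4R_i\le24^{j/2}\bigl(\E\,\Phi(y)\bigr)^{1/2}.$$
Similarly, \eqref{y} and \eqref{hyp} give
$$\E\,\Phi(y)=\E\bigl[\Phi(v)|w|^2/\|T_B\|^2\bigr]
\le2^{j/2}\bigl(\E\,\Phi(v)\bigr)^{1/2}.$$
Together, $\E\,\Phi(v)\ge(2\cdot864^2)^{-j}\ge2\cdot10^{-7j}$. Hence
$\Phi(v)\ge10^{-7j}$ with probability at least $10^{-7j}$.

Finally, for fixed $v$, H\"older's inequality and $M_j=1$ give
$$\Phi(v)=\E_{X,X'}\bigl[(v\cdot X)^i\,\overline{(v\cdot X')}^{\,i}\,
(X\cdot X')^{j-i}\bigr]\le\|v\cdot X\|_j^{2i}.$$
So $\Phi(v)\ge10^{-7j}$ implies $\|v\cdot X\|_j^2\ge10^{-17500}$. The real and
imaginary parts of $v$ have length at most $1$, and one of them retains at
least half of $\|v\cdot X\|_j$. We may take $\Lambda=4\cdot10^{17500}$.
\end{proof}

\section{The upper bound}

\begin{theorem}\label{ub}
There is an absolute constant $c>0$ such that every packing $P$ of $n\ge2$
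balls in $\R^d$ has $k(P)\le49\,n^{1-c/L}$.
\end{theorem}

Fix a positive multiple $j$ of $4$, to be chosen at the end, and put
$$D=2+d/j.$$
We name a ball by its center $x$ and write $r_x$ for its radius. As in
\cite{KS}, we attach a larger concentric sphere to each ball. Here its radius
is $\sqrt2\,r_x$, and we use the power of a point $z$ with respect to it:
$$\pi_z(x)=|x-z|^2-2r_x^2.$$
For a nonempty set $Y$ of balls, let $M_p(Y,z)$ be $M_p(x-z)$ with $x$ uniform
in $Y$. Call $Y$ a \emph{cluster}, with center $z$ and level $s>0$, if
$$\pi_z(x)\ge s\ \text{ for all }x\in Y,\qquad\text{and}\qquad
M_j(Y,z)\le s/16.$$
Similarities of $\R^d$ take clusters to clusters.

We begin with the easy half of the argument: few balls of one cluster meet
balls of another, whatever their relative size and position.

\begin{lemma}\label{two}
Let $Y,Y'$ be clusters, possibly equal, with centers $z,z'$ and levels $s,s'$.
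Let $e$ be a unit vector with $z'-z\in\R e$. If the balls $x\in Y$ and
$y\in Y'$ intersect, then at least one of the following holds:
\begin{equation}\label{three}
\bigl(e\cdot(x-z)\bigr)^2\ge\frac s4,\quad
\bigl(e\cdot(y-z')\bigr)^2\ge\frac{s'}4,\quad
\kappa(x,y):=\frac{2(x-z)\cdot(y-z')}{\sqrt{ss'}}\ge1.
\end{equation}
For independent uniform $x\in Y$ and $y\in Y'$, each of the first two events
has probability at most $2^{-j}$, and $\E\,\kappa(x,y)^j\le8^{-j}$. In
particular at most $3\cdot2^{-j}|Y||Y'|$ pairs $(x,y)$ intersect.
\end{lemma}

\begin{proof}
Put $\xi=e\cdot(x-z)$ and $\zeta=e\cdot(y-z')$. Projecting orthogonally to $e$,
$$2r_x^2+2r_y^2\ge(r_x+r_y)^2\ge|x-y|^2\ge|(x-z)-(y-z')|^2-2\xi^2-2\zeta^2.$$
Therefore
$$(x-z)\cdot(y-z')+\xi^2+\zeta^2\ge\frac{\pi_z(x)+\pi_{z'}(y)}2
\ge\frac{\sqrt{ss'}}2+\frac s4+\frac{s'}4,$$
which implies \eqref{three}. The remaining claims follow from \eqref{cs} and
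Markov's inequality.
\end{proof}

The other half is that clusters are unavoidable. We find one by repeatedly
moving the center toward a dense part of the set, as Andoni and Razenshteyn
\cite{AR} do in nearest neighbor search. Theorem~\ref{mom} lets each move gain
a constant factor.

\begin{lemma}\label{find}
There is an absolute constant $K\ge1$ with the following property. Let $Q$ be
a packing of at least $D^{Kj}$ balls, with radii in $[1,1+1/(8D)]$ and centers
within distance $64$ of a point $z_0$. Then $Q$ contains a cluster of at least
$2^j$ balls. Such a cluster, with its center and level, can be found in
expected time $(d|Q|)^{O(1)}$.
\end{lemma}

\begin{proof}
Put $J=2^{400}j+1$ and $\eta=1/(128\Lambda)$. We first prove two estimates for
a set $Y\subset Q$ with $|Y|\ge(2^{17}D)^J$ and a point $z$. The first is
\begin{equation}\label{up}
M_J(Y,z)\le4s\quad\text{if $\pi_z\le s$ on $Y$ and }\frac1{32D}\le s\le2^{12}.
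\end{equation}
Let $t=(x-z)\cdot(y-z)$ for independent uniform $x,y\in Y$. If $x\ne y$, then
$|x-y|\ge r_x+r_y$, and so
$$2t\le\pi_z(x)+\pi_z(y)+(r_x-r_y)^2\le4s.$$
If $x=y$, which has probability $1/|Y|$, then $t\le2^{13}\le2s\cdot2^{17}D$.
Thus $\E\,t_+^J\le2(2s)^J$. Since $J$ is odd and $\E\,t^J\ge0$ by
\eqref{tens}, we get $\E|t|^J\le2\,\E\,t_+^J\le(4s)^J$, as claimed.

The second estimate is the usual rank bound \cite{Welch}:
\begin{equation}\label{low}
M_j(Y,z)\ge\frac1{4D}.
\end{equation}
The matrix $G$ with entries $((x-z)\cdot(y-z))^{j/2}$, $x,y\in Y$, has rank at
most
$$\binom{d+j/2-1}{j/2}\le(2eD)^{j/2}\le(2D)^j.$$
At most one center is at distance less than $1$ from $z$, so $\tr G\ge|Y|/2$.
Now $|Y|^2M_j(Y,z)^j=\tr G^2\ge(\tr G)^2/\operatorname{rank}G$ gives
\eqref{low}.

Let $s_l=2^{12}(1-\eta)^l$, and let $\ell$ be the first index with
$s_\ell<1/(16D)$. Then $s_\ell\ge1/(32D)$ and $\ell=O(\log D)$. Since $D\ge2$,
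we can choose an absolute constant $K$ so that
$$\eta^{J\ell}D^{Kj}\ge2\,(2^{17}D)^J.$$
Starting from $Y_0=Q$ and $z_0$, we try to construct sets $Y_l\subset Q$ and
points $z_l$ with
$$|Y_l|\ge\eta^{Jl}|Q|\qquad\text{and}\qquad\pi_{z_l}\le s_l\text{ on }Y_l.$$
The construction cannot reach $l=\ell$, because \eqref{up} and \eqref{low}
would give $1/(4D)\le4s_\ell$. So it is enough to show that at a stage
$l<\ell$ we can either continue or exhibit a cluster.

Write $z=z_l$ and $s=s_l$. If $\pi_z\le s/2$ on at least half of $Y_l$, we
continue with that half and the same center. Otherwise let
$Y=\{x\in Y_l\mid\pi_z(x)>s/2\}$, which has at least
$|Y_l|/2\ge(2^{17}D)^J\ge2^j$ elements. If $M_j(Y,z)\le s/32$, then $Y$ is a
cluster with center $z$ and level $s/2$.

In the remaining case, \eqref{up} gives
$$s/32<M_j(Y,z)\le M_{2j}(Y,z)\le\dots\le M_{2^{400}j}(Y,z)\le4s.$$
Since $e^{400/80}>128$, one of the numbers $p=j,2j,4j,\dots,2^{399}j$
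satisfies $M_{2p}(Y,z)\le e^{1/80}M_p(Y,z)$. By Theorem~\ref{mom} and
\eqref{cs}, there is a unit vector $u$ for which $\xi=u\cdot(x-z)$, with $x$
uniform in $Y$, satisfies
$$\|\xi\|_p^2\ge\frac s{32\Lambda}=4\eta s,\qquad\E\,\xi^{2p}\le(4s)^p.$$
The Paley--Zygmund inequality, applied to $\xi^p$, yields
$$\Pr[\xi^2\ge\eta s]\ge(1-2^{-p})^2\,\frac{(\E\,\xi^p)^2}{\E\,\xi^{2p}}
\ge\frac{\eta^p}2.$$
After changing the sign of $u$ if necessary, the set
$Y_{l+1}=\{x\in Y\mid\xi\ge\sqrt{\eta s}\}$ has at least
$\eta^p|Y_l|/8\ge\eta^J|Y_l|$ elements. Put $z_{l+1}=z+\sqrt{\eta s}\,u$. For
$x\in Y_{l+1}$,
$$\pi_{z_{l+1}}(x)=\pi_z(x)-2\sqrt{\eta s}\,\xi+\eta s\le(1-\eta)s=s_{l+1},$$
so the construction continues.

Every step is a direct computation, except for finding $u$. By the second part
of Theorem~\ref{mom}, this takes an expected number of at most
$\Lambda^J=|Q|^{O(1)}$ random trials, and each trial can be checked.
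\end{proof}

We record how large $j$ can be. For every $\delta>0$ there is $c_0\in(0,1/2]$
such that
\begin{equation}\label{par}
j\le j_0:=\frac{c_0\log n}L\qquad\text{implies}\qquad D^j\le n^\delta.
\end{equation}
Indeed, $j\log(2+d/j)$ increases with $j$. Since $L\ge\log2>c_0$, we have
$2+d/j_0\le e^LL/c_0$, and hence
$j_0\log(2+d/j_0)\le c_0\bigl(2+\log_2(1/c_0)\bigr)\log n$.

\begin{proof}[Proof of Theorem~\ref{ub}]
Remove clusters from $P$ one at a time until the remainder $P_0$ contains none.
There are three kinds of kissing pairs.

First, there are pairs in which both balls were removed. By Lemma~\ref{two},
summed over ordered pairs of clusters, there are at most
$\frac32\,2^{-j}n^2$ of these.

Second, there are pairs in which one radius is at least three times the other.
Consider the balls of radius at least $3r_x$ that kiss a ball $x$, and shrink
each toward its kissing point until its radius is $3r_x$. Their centers are
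then at distance $4r_x$ from $x$ and at least $6r_x>4\sqrt2\,r_x$ from each
other. Seen from $x$ they make pairwise obtuse angles, so there are at most
$d+1$ of them. This kind contributes at most $(d+1)n\le Djn$ pairs.

Every other pair consists of a ball $x$ and a ball $y\in P_0$ with
$r_x/3<r_y<3r_x$. Fix $x$, and cover this range of radii by at most $20D$
intervals $[r,(1+1/(8D))r]$ with $r\ge r_x/3$. The balls $y$ belonging to one
interval have centers within $5r$ of $x$. As $P_0$ contains no cluster,
Lemma~\ref{find} shows, after scaling, that there are fewer than $D^{Kj}$ of
them. Altogether
$$k(P)\le3\cdot2^{-j}n+2Dj+40D^{Kj+1}\le3\cdot2^{-j}n+D^{(K+2)j}.$$

Apply \eqref{par} with $\delta=1/(2K+4)$. If $j_0<4$, then
$k(P)\le n\le16\cdot2^{-j_0}n$. Otherwise let $j$ be the largest multiple of
$4$ not exceeding $j_0$. Since $2^{j_0}\le\sqrt n$,
$$k(P)\le48\cdot2^{-j_0}n+\sqrt n\le49\cdot2^{-j_0}n.$$
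This is the theorem with $c=c_0\log2$.
\end{proof}

\begin{remark}\label{gap}
The same proof shows that between two packings of $n$ unit balls each there
are $O(n^{2-c/L})$ intersecting pairs. Apply this to a set of $n$ unit vectors
with inner products at most $\alpha$, where $d^{-1/2}\le\alpha\le1/2$, and to
a random rotation of that set. The result is the classical bound
$\log n=O(d\alpha^2\log(1/\alpha))$ for spherical codes. As far as we know, it
is open whether the logarithm in that bound is needed. Replacing $L$ by $o(L)$
in the statement about two packings would improve it.
\end{remark}

\section{The lower bound}

\begin{theorem}\label{lb}
If $d\ge2$ and $n=d^a$ with $a\ge2$, then $k_c(n,d)\ge a^{-13a}\,n$.
\end{theorem}

A row of $n$ balls shows that $k_c(n,d)\ge1$, which settles the case
$d\le a^{13}$. For larger $d$ we use Reed--Solomon codes, following \cite{KM}.
Since $a^{-13a}=n^{-13\log a/\log d}$, Theorems~\ref{ub} and~\ref{lb} together
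give Theorem~\ref{main}.

\begin{proof}
Let $d>a^{13}$, choose a prime $q$ with $\sqrt d/2\le q\le\sqrt d$, and put
$b=\lfloor4a\rfloor$. Then $q\ge d^{1/4}>a^3\ge b$ and $q^{b+1}\ge n$.

To each polynomial of degree at most $b$ over $\mathbb F_q$, assign the
indicator vector of its graph, a point of $\R^{q^2}\subset\R^d$. Two distinct
polynomials agree in at most $b$ places. So these points are the centers of a
packing of balls of diameter $\sqrt{2(q-b)}$, and two balls kiss exactly when
the difference of their polynomials has $b$ distinct roots. The fraction of
pairs that kiss is therefore at least
$$(q-1)\binom qb\Big/q^{b+1}\ge\tfrac12\,b^{-b}.$$
For a random choice of $n$ of the balls, the expected average kissing number
is at least $(n-1)b^{-b}/2\ge na^{-12a}/4\ge a^{-13a}n$.
\end{proof}

\section{The algorithm}

It remains to prove Theorem~\ref{alg}. Lemma~\ref{two} does more than count:
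it detects the close pairs by a polynomial of degree $j$ that is small on
average. Summing such a polynomial over groups of points and evaluating all
the sums by one matrix product is the method of Valiant \cite{Va} and of
\cite{AW,ACW}. We use the following theorem of Coppersmith \cite{Co}: an
$N\times\lfloor N^{0.1}\rfloor$ matrix and an $\lfloor N^{0.1}\rfloor\times N$
matrix can be multiplied with $N^2(\log N)^{O(1)}$ arithmetic operations.
Widely separated points, to which Lemma~\ref{find} does not apply, are handled
by the hash functions of Datar, Immorlica, Indyk and Mirrokni \cite{DIIM}.

\begin{proof}[Proof of Theorem~\ref{alg}]
We suppress factors $(d\log n)^{O(1)}$. Apply \eqref{par} with a small absolute
constant $\delta$, chosen so that each quantity of size $D^{O(j)}$ below is at
most $n^{0.01}$. If $j_0<4$, compare all pairs. Otherwise let $j$ be the
largest multiple of $4$ not exceeding $j_0$. It suffices to achieve expected
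time $O(2^{-j}n^2)$, a quantity that is at least $n^{3/2}$.

Let $m_0=8^j\lceil D^{Kj}\rceil$ and $m=2^jm_0$. Divide the points into blocks
of between $m$ and $2m$ points. Compute the least distance that occurs inside
a block, and scale so that it equals $2$. The unit balls about the points of
each block then form a packing. The closest pairs are among the pairs at
distance at most $2$, which we call \emph{close}. We shall find all close
pairs.

Call a set \emph{spread} if it consists of $8^j$ points at mutual distances
greater than $64$. While at least $m_0$ points remain in a block, choose
greedily a maximal subset of them with mutual distances greater than $64$.
Either it contains a spread set, which we remove, or some point of it has at
least $D^{Kj}$ remaining points within distance $64$. In the latter case we
remove a cluster of at least $2^j$ points, using Lemma~\ref{find}. All this
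takes expected time $nm^{O(1)}$. At most $2^{-j}n$ points are left over, and
we compare each of them with every other point.

Next we find the close pairs that have a member in a spread set. Let
$$H(x)=\lfloor g\cdot x/4+\theta\rfloor,$$
where $g$ is a standard real Gaussian vector and $\theta$ is uniform in
$[0,1]$. Two points at distance at most $2$ have the same value of $H$ with
probability at least $1/2$. For two points at distance greater than $32$ the
probability is at most $1/8$. In one round, draw $j$ independent functions $H$,
sort all points by their $j$-tuples of values, and compare every pair that has
equal tuples and has a member in a spread set. A given point is within $32$ of
at most one member of a given spread set, so it is compared with at most
$1+8^j8^{-j}=2$ members on average. A round thus takes expected time
$O(n+8^{-j}n^2)$. After $\lceil3\cdot2^j\log n\rceil$ rounds, each close pair
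of this kind has been missed with probability at most $n^{-3}$. This is the
only source of error.

A close pair with both members in clusters satisfies one of the three
conditions \eqref{three}. There are at most $2^{-j}n$ clusters. So we have
time to test the first condition for every clustered point $x$ and every
cluster $Y'$, and to compare $x$ with all of $Y'$ when it holds. By
Lemma~\ref{two} this makes at most $2^{-j}n^2$ comparisons. By symmetry it also
covers the second condition.

For the third condition, divide each cluster into groups of between $2^j$ and
$2^{j+1}$ points. There are at most $N=\lceil2^{-j}n\rceil$ groups. For groups
$G,G'$ put
$$S(G,G')=\sum_{x\in G}\sum_{y\in G'}\kappa(x,y)^j.$$
This is the inner product of the symmetric tensor
$(2/s)^{j/2}\sum_{x\in G}(x-z)^{\otimes j}$ with the corresponding tensor for
$G'$. Symmetric tensors of order $j$ form a space of dimension
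$$\binom{d+j-1}j\le(eD)^j\le n^{0.01}\le N^{0.1}.$$
Their coordinates can be computed in time $O(n^{1.01})$, and Coppersmith's
theorem then gives all the $S(G,G')$ in time $O(N^2)$. Because $j$ is even,
$S(G,G')\ge1$ whenever some pair in $G\times G'$ satisfies the third condition.
We compare all pairs in $G\times G'$ whenever $S(G,G')\ge1$. By
Lemma~\ref{two} the nonnegative numbers $S(G,G')$ have sum at most
$8^{-j}n^2$. The number of comparisons is therefore at most
$4^{j+1}8^{-j}n^2=4\cdot2^{-j}n^2$.
\end{proof}

\end{document}
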